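# A string manifold whose Witten genus is the moonshine module

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a closed connected string manifold with a smooth effective action of the Monster whose equivariant Witten genus is exactly the moonshine module. Hirzebruch asked for a Monster manifold of dimension 24, and Gettig recently proved that no connected one exists. Our manifold has large dimension. It comes from a realization theorem valid for every finite group. The main tool is discrete torsion at supersingular elliptic curves.

## 1. Introduction

Let $G$ be a finite group. A *string $G$-manifold* is a closed spin manifold $X$ with $\lambda(X)=\frac12p_1(X)=0$ in $H^4(X;\mathbb Z)$, together with a smooth $G$-action lifted to the spin structure. If $d=\dim X$ is divisible by 24, its normalized equivariant Witten genus is

$$Z(X)=q^{-d/24}\operatorname{ind}_G\Big(\mathcal D\otimes\bigotimes_{n\ge1}S_{q^n}T_{\mathbb C}X\Big)\in R(G)((q)),$$

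where $\mathcal D$ is the Dirac operator.

Hirzebruch [HBJ, pp. 86–87] asked for a 24-manifold with $Z=j-744$ and an action of the Monster $\mathbb M$. His aim was to obtain the representations of monstrous moonshine as indices of twisted Dirac operators. The best previous results are these.

- Mahowald and Hopkins [MH] constructed such a manifold without the action.
- For trivial $G$, all Witten genera are known: $\pi_*MString\to\pi_*tmf$ is onto. This was announced in [Ho] and proved by Devalapurkar [D].
- Ganter [Ga] described how equivariant Witten genera transform like the series of generalized moonshine.
- Gettig [Ge] proved that $\mathbb M$ cannot act smoothly and nontrivially on a connected 24-manifold as above.

Gettig's obstruction uses the equality $24=2(13-1)$. It leaves open whether the moonshine module $V^\natural$ is the genus of any manifold. We show that it is.

**Theorem A.** *There is a connected string $\mathbb M$-manifold $X$, with effective action, such that $Z(X)=V^\natural$ in $R(\mathbb M)((q))$.*

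Put $n^*=n\gcd(n,12)$. Modular functions are assumed holomorphic on the upper half-plane and meromorphic at the cusps.

**Theorem B.** *Let $V=\sum_{i\gg-\infty}V_iq^i$ be a series of virtual rational representations of a finite group $G$. Suppose that for each $g\in G$, of order $n$, the series $T_g=\sum\operatorname{tr}(g|V_i)q^i$ is a modular function for $\Gamma_0(n^*)$. Then $V=Z(X)$ for a connected string $G$-manifold $X$ with effective action.*

Theorem A follows. The module $V^\natural$ is defined over $\mathbb Q$ [FLM]. By Borcherds [B], its series $T_g$ are those tabulated in [CN], whose levels divide $n^*$.

We obtain no bound on $\dim X$, and we do not recover the vertex algebra structure. The string structure on $X$ is not required to be $G$-invariant.

**The method.** Ando and French [AF] showed that changing a $BU\langle6\rangle$-structure changes the supersingular Borel-equivariant sigma genus by discrete torsion, which they identify with the Weil pairing. We exploit the nontriviality of this pairing. A $p$-group $P$ permutes the translates of a string structure, and so it permutes the associated discrete torsion characters. At a supersingular point this permutation action is free. That kills the obstruction to making certain spin $P$-manifolds string (§3). We then construct enough such manifolds (§§4–6) and apply induction theorems (§7).

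We use Devalapurkar's result in the following form.

**(D)** [D, Theorem 1.2 and §3] *There is a ring map $B\to MString$ such that $B\to tmf$ is onto on homotopy and an equivalence through dimension 12. Moreover, $BP_*B$ is polynomial over $BP_*$ on generators of degrees 8 and 12.*

In particular $E_4$, $2E_6$, $E_4^3\Delta^{23}$ and $\Delta^{24}$ are Witten genera of string manifolds [Ho].

## 2. Operations on genera

Write $W=\eta^dZ$ for the unnormalized genus, and $Z_g,W_g$ for the traces of $g$.

Let $A(G)$ be the set of genera $Z(X)$ of string $G$-manifolds whose components have dimensions divisible by 576. It is a ring containing the permutation characters. It is closed under induction and under pullback along homomorphisms. Put $A_p(G)=A(G)\otimes\mathbb Z_{(p)}$.

By (D), $\mathbb Z[j]\subset A(1)$, and there is a connected string 576-manifold $D$ with $Z(D)=1$. We arrange $\chi(D)=0$ by connected sums with $(\mathbb{OP}^2)^{36}$ and products of spheres, which have genus zero.

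For $H\le G$, the *norm* of such an $H$-manifold $X$ is the string $G$-manifold $\operatorname{Map}_H(G,X)$. Its spinors and its index are graded tensor powers. Hence

$$Z_g(\operatorname{Map}_H(G,X))=\prod_i Z_{h_i}(X)(q^{d_i}).\tag{1}$$

Here the $d_i$ are the cycle lengths of $g$ on $G/H$, and $h_i\in H$ is the corresponding conjugate of $g^{d_i}$. In particular, $U_G=D^G$ has $Z(U_G)=1$.

A *pair* $(X,E)$ consists of a closed $G$-manifold $X$, a real $G$-vector bundle $E$, and an equivariant spin structure on $TX-E$. Its dimension is $\dim X-\operatorname{rk}E$. Its genus is defined with $TX-E$ in place of $TX$, twisting by the $K$-theory Euler class of $E$. Put

$$\sigma(z)=(e^{z/2}-e^{-z/2})\prod_{n\ge1}\frac{(1-q^ne^z)(1-q^ne^{-z})}{(1-q^n)^2},\qquad \zeta=\sigma'/\sigma .$$

The Atiyah–Singer fixed point formula reads

$$W_g(X,E)=\sum_{F\subset X^g}\int_F\prod_i\frac{\alpha_i}{\sigma(\alpha_i)}\cdot\frac{\prod_k\sigma(\gamma_k)}{\prod_l\sigma(\beta_l)}.\tag{2}$$

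The $\alpha_i$ are the formal roots of $TF$. The $\beta_l$ and $\gamma_k$ are those of the normal bundle and of $E|_F$, shifted by logarithms of the eigenvalues of $g$. The spin lift fixes the signs.

**Lemma 2.1.** *For large $k$, any $G$-bundle $E$ on $X$ has a transverse equivariant section over $Y=X\times U_G^k$. Hence a pair of dimension divisible by 576 with $\lambda(TX-E)=0$ has its genus in $A(G)$.*

*Proof.* Since $D$ has a nowhere zero vector field, $TY$ contains the trivial bundle $\mathbb R[G]^k$. So for large $k$ there is an equivariant surjection $\Pi:TY\to E$.

Let $N_y\subset T_yY$ be the complement of the $G_y$-fixed vectors. We seek an equivariant section $f$ with $\nabla f$ uniformly close to $\Pi$ on every $N_y$. Near an orbit, $f(\exp v)=\Pi v$ works. These local sections patch by an invariant partition of unity, because invariant functions have zero derivative on $N_y$.

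Equivariant polynomial maps of bounded degree give a finite-dimensional space of sections spanning every $E_y^{G_y}$. By Sard's theorem, a small perturbation makes $f$ transverse to zero in $E^{G_y}$ along each orbit-type stratum. At a zero, $df$ is then onto both the fixed and the moving part of $E_y$.

The zero locus has stable tangent bundle $TX-E+TU_G^k$ and the same normalized genus as the pair. ∎

**Lemma 2.2.** *Every element of $A(G)$ is the genus of a connected string $G$-manifold with effective action.*

*Proof.* Equalize dimensions using powers of $D$, and multiply by $U_G$. Free orbits are now dense. Connect the manifold by equivariant 0-surgeries on free orbits. These preserve the equivariant spin bordism class and the condition $\lambda=0$. ∎

It remains to prove $V\in A_p(G)$ for every prime $p$. Fix $p$ from now on.

## 3. Discrete torsion kills the string obstruction

Spectra in this section are $p$-local, and group actions on them are Borel actions.

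For even $k\ge4$, let $L_k$ be the minimal almost parallelizable $2k$-manifold of [MK]. Write $B_k/2k=n_k/d_k$ in lowest terms, where $B_k$ is the Bernoulli number. Then:

- its normal map factors through $d_k$ times a generator of $\pi_{2k}BString$;
- its only nonzero Pontryagin number is divisible by $(k-1)!\,d_k$;
- $W(L_k)$ is $n_kE_k$ times $\pm1$ or $\pm2$.

For $p\ge5$, the numbers $n_{p\pm1}$ are prime to $p$ (von Staudt, Kummer). The forms $E_{p-1}$ and $E_{p+1}$ have no common zero on elliptic curves in characteristic $p$ (Igusa).

Let $M'$ be the Thom spectrum of the fibre of $p\lambda:BSpin\to K(\mathbb Z,4)$. Then

$$M'=MString\otimes_{\mathbb S[K(\mathbb Z/p,2)]}\mathbb S.$$

**Lemma 3.1.** *There is $s\in\pi_*MString$, with $W(s)$ a power of $\Delta^{24}$, which is nilpotent in $K(2)_*M'$ and in $K(n)_*MString$ for $3\le n\le\infty$.*

*Proof.* For connective spectra, connective Morava $K$-theory $k(n)$ agrees with mod $p$ homology in degrees below $2p^n-2$.

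Let $p$ be odd. Under the Adams splitting, $K(\mathbb Z,3)\to BString$ factors through the factor whose bottom homotopy group is $\pi_{2p+2}$. The fundamental class of that factor pulls back to a unit times $\beta P^1\iota_3$. Its further pullback to $K(\mathbb Z/p,2)$ is nonzero: on $B(\mathbb Z/p)^2$ it gives $\pm(x^py-xy^p)$.

So some $b\in H_{2p+2}(K(\mathbb Z/p,2);\mathbb F_p)$ maps to the Hurewicz image of a generator of $\pi_{2p+2}BString$. The class $b$ vanishes in $k(2)_*M'$.

The homology of $K(\mathbb Z/p,2)$ is a tensor product of exterior and divided power algebras. Since $2p(p+1)<2p^3-2$, we get $b^p=0$ in $k(n)$-homology for $n\ge3$. It therefore suffices to make $s$ a multiple of $b$ in $k(n)_*MString$ for all $n\ge2$.

*Case $p\ge5$.* Here $L_{p-1}$ maps to zero and $L_{p+1}$ to a multiple of $b$. A power of $\Delta^{24}$ lies in the ideal $(p,E_{p-1},E_{p+1})$ of $\mathbb Z_{(p)}[E_4,E_6]$. Take a corresponding $s\in(p,L_{p-1},L_{p+1})$.

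*Case $p\le3$.* Let $s$ come from a lift of $\Delta^{24}$ to $\pi_*B$. By (D), $MU_*B\to MU_*tmf$ is injective, and its image contains the Weierstrass coefficients $a_1,\dots,a_6\in MU_*tmf$ of [Ma]. So the $MU$-Hurewicz image of $s$ is $\Delta(a_1,\dots,a_6)^{24}$.

If $p=3$, then $\Delta\in(3,b_2,b_4)$ in the usual Weierstrass notation. Also $H_4MString=0$, and $H_8(MString;\mathbb F_3)$ is spanned by $b$. This proves the claim.

If $p=2$, then $\Delta\in(2,a_1,a_3)$ and $H_2MString=H_6MString=0$. This handles $n\ge3$. For the Thom class $U$ of $M'$ we have

$$Q_2U=w_7U=(Sq^3Sq^1\iota_3)U\ne0,$$

where $\iota_3$ is the fundamental class of $K(\mathbb Z/2,3)$. Hence $v_2=0$ in $k(2)_*M'$, and $K(2)_*M'=0$. ∎

Let $P$ be a finite $p$-group. Let $M_P$ be the Thom spectrum of the fibre of the diagonal map

$$\lambda:BSpin\to K(\mathbb Z,4)^P .$$

It is the bordism spectrum of spin manifolds with a family of string structures indexed by $P$. It is a commutative $MString$-algebra, and $P$ acts by permuting the structures. Put

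$$Q=\operatorname{cofib}(M_P\to MSpin)[s^{-1}].$$

**Theorem 3.2.** *Let $V$ be a real representation of $P$ with $\dim V\neq1$. Let $\xi:\mathbb S\to S^V$ be a $P$-map that is nonequivariantly null. Then $\xi\wedge Q$ is null as a $P$-map.*

*Proof.* Put $M=M_P[s^{-1}]$, $\widehat M=L_{T(2)}M$ and $N=Q/p^\infty$.

*Step 1: $N$ is an $\widehat M$-module.* By Lemma 3.1 and the nilpotence theorem [HS], $M$ annihilates finite spectra of type 3. So $M\to\widehat M$ is an equivalence after smashing with any finite spectrum of type at least 2.

Since $K(\mathbb Z,3)$ is $K(1)$-acyclic, $N$ is acyclic rationally and at height 1. It is therefore a colimit of finite spectra of type at least 2. Thus $N\simeq N\otimes_M\widehat M$, compatibly with $P$.

*Step 2: $\pi_0\widehat M$ has an element of trace 1.* Put $L=\mathbb F_p^P$. Changing the string structures gives an equivariant ring map

$$\mathbb S_{T(2)}[K(L,2)]\to\widehat M .$$

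For height 2 Lubin–Tate theory $E$ over $\overline{\mathbb F}_p$, the ring $E_0^\vee K(L,2)$ is naturally the ring of $E_0$-valued functions on $L^*$ [RW, HL]. The points of $L^*$ are the discrete torsion characters.

By [CSY, §4], there is an idempotent $\varepsilon\in\pi_0\mathbb S_{T(2)}[K(\mathbb Z/p,2)]$ whose inversion is the augmentation. Each $v\in L$ thus gives an idempotent $\varepsilon_v$. Its $E$-Hurewicz image is the indicator function of $\{x:x(v)=0\}$. By the nilpotence theorem, identities between idempotents can be checked in $E$-homology.

Let $\mathbf 1\in L$ be the diagonal vector. Inverting $\varepsilon_{\mathbf 1}$ in $L_{T(2)}MString[s^{-1}]$ gives $L_{T(2)}M'[s^{-1}]$, which is zero by Lemma 3.1. So $\varepsilon_{\mathbf 1}=0$ in $\pi_0\widehat M$.

The group $P$ acts freely on the set of lines $\ell=\mathbb F_px\subset L^*$ with $x(\mathbf 1)\ne0$. Indeed, an element $g\ne1$ fixing $\ell$ fixes $x$, and then $x(\mathbf 1)$ is a multiple of the order of $g$, hence zero.

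The indicator of $\ell\smallsetminus0$ is $\prod_{v\perp\ell}\varepsilon_v-\prod_v\varepsilon_v$. Summing over one line in each orbit gives an element $\delta$ with

$$\sum_{g\in P}g\delta=1-\varepsilon_{\mathbf 1}=1\quad\text{in }\pi_0\widehat M.$$

*Step 3.* Every $\pi_0\widehat M$-module with compatible $P$-action therefore has no higher $P$-cohomology. By the homotopy fixed point spectral sequence, a $P$-map into $\Sigma^{-1}S^V\wedge N$ is null as soon as its underlying map is null.

The map $\xi$ is rationally null, so it lifts to a $P$-map $\tilde\xi:\mathbb S\to\Sigma^{-1}S^V/p^\infty$. Since $\pi_1S^V\otimes\mathbb Q=0$, this lift is nonequivariantly null. Hence $\tilde\xi\wedge Q$ is null, and so is $\xi\wedge Q$. ∎

Call a $P$-pair *good* if $\lambda(TX-E)$ vanishes nonequivariantly on the singular set $\bigcup_{g\ne1}X^g$. Products of good pairs are good.

**Corollary 3.3.** *Let $H=C\rtimes P$ with $C$ of odd order. Let $(X,E)$ be an $H$-pair of dimension $d\in576\mathbb Z$ which is good for $P$, with $C$ acting trivially on $X$.*

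*(a) $(|P|-\mathrm{reg}_P)\,Z(X,E)\in A_p(H)$.*

*(b) If $E=E'\oplus V$ for a 2-dimensional real representation $V$ of $P$, then $Z(X,E)\in A_p(H)$.*

*Proof.* Choose a string structure for $TX-E$ on an invariant regular neighbourhood $T$ of the singular set. Its translates form an equivariant family indexed by $P$.

The complement of the interior of $T$ is a free $P$-manifold over $X$, with such a family on its boundary. By Pontryagin–Thom it defines

$$o\in\pi_d(X^{-E}\wedge Q)_{hP}.$$

Suppose a class of this kind vanishes. After multiplying by a power of $s$ and an integer prime to $p$, we can replace the complement by a free manifold over which the string structure extends. This does not change the equivariant spin bordism class over $X$. The action of $C$ on the bundles is carried along and lifts uniquely to spin structures. Lemma 2.1 then puts the genus in $A_p(H)$.

For (a), the class of $|P|X\sqcup-(P\times X)$ is $\xi o$, where $\xi=|P|-[P]:\mathbb S\to\mathbb S$.

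For (b), multiply $X$ by a power of $U_P$. Let $Y$ be the zero locus of a transverse section of $V$, and choose $\partial T$ transverse to $Y$. The pair $(Y,E')$ has the same normalized genus as $(X,E)$. Its class is $\xi o$, where $\xi:\mathbb S\to S^V$ is the inclusion.

In both cases $\xi o=0$ by Theorem 3.2. ∎

## 4. Elements of invertible order

Let $\mathcal O_\Bbbk(N)$ be the ring of modular functions for $\Gamma_0(N)$ with $q$-coefficients in $\Bbbk$. Put $\mathcal O(N)=\mathcal O_{\mathbb Z_{(p)}}(N)$. For $C_n=\langle c\rangle$, put $a=2\pi i/n$, and let $\omega$ be the character with $\omega(c)=e^a$. Set

$$\mathsf e=\prod_{k=1}^{n-1}\sigma(ka)=i^{n-1}n\,\eta(n\tau)^2/\eta(\tau)^{2n}.$$

In this section either $\Bbbk=\mathbb Q$, or $\Bbbk=\mathbb Z_{(p)}$ with $p\nmid n$.

Let $\mathcal M_*(n)$ be the ring of weakly holomorphic modular forms over $\Bbbk$ for elliptic curves with a point of order $n$. We expand them on the Tate curve with the point $e^a$. For $n\ge3$, the normal form $y^2+a_1xy+a_3y=x^3+a_2x^2$ shows that $\mathcal M_*(n)$ is generated by $\Delta^{-1}$ and

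$$a_1=2\zeta(2a)-4\zeta(a),\qquad a_2=\frac{\sigma(3a)}{\sigma(a)\sigma(2a)^2},\qquad a_3=\wp'(a)=-\frac{\sigma(2a)}{\sigma(a)^4}.$$

For $n=2$ it is generated by $\Delta^{-1}$, $3\wp(a)$ and $\sigma(a)^{-4}$.

A *Real pair* is a pair with equivariant complex structures on $X$ and $E$, an equivariant square root of $\det(TX-E)$, and a complex conjugation on all these data. The square root gives a spin structure. Conjugation lifts to an involution of it when the complex rank of $TX-E$ is divisible by 4.

**Proposition 4.1.** *Every element of $\mathcal O_\Bbbk(n^*)$ is the value at $c$ of an element of $A(C_n\rtimes\operatorname{Aut}C_n)\otimes\Bbbk$. Every element of $\mathcal M_0(n)$ is the value at $c$ of an element of $A(C_n)\otimes\Bbbk$.*

*Proof.* The case $n=1$ is $\mathbb Z[j]\subset A(1)$. For $n\ge2$, put $h=\gcd(n,12)$ and $\nu=\mathsf e^{12/h}$. Let $R$ be the weight zero part of $\mathcal M_*(n)[\nu]$.

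*Step 1: realizing $R$.* Let $n\ge3$. By (2), a product $\prod\sigma(k_ia)$ with $\sum k_i$ even is the value of the Real pair $(\mathrm{pt},\bigoplus\omega^{k_i})$. The Real pair $(\mathbb{CP}^1,T\otimes\omega^k\oplus\omega^k)$ has value $2\zeta(ka)\sigma(ka)^2$. These pairs have $\lambda=0$. They realize $a_1,a_2,a_3,\nu$ after multiplication by a power of $\mathsf e^2$.

The pair with $W_c=\mathsf e^{288}$ has

$$Z_c=n^{288}(\Delta(n\tau)/\Delta(\tau))^{24}.$$

This is a unit in the integral closure of $\Bbbk[j]$, so its inverse is a polynomial in it over $\Bbbk[j]$. We may therefore cancel the powers of $\mathsf e$.

Since $\Delta$ is a polynomial in the $a_i$, every element of $R$ can be written with denominator a power of $\Delta^{24}$. Hence $R$ consists of values of $A(C_n\rtimes\{\pm1\})\otimes\Bbbk$.

For $n=2$, argue in the same way without conjugation, using

$$W_c(\mathbb{CP}^2,T\otimes\omega)=-\tfrac32\wp(a)\sigma(a)^2.\tag{3}$$

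*Step 2: identifying $R$.* Put $\Bbbk'=\Bbbk[e^{2\pi i/n^*}]$. Let $R'$ be the ring of modular functions for $\Gamma_1(n)\cap\Gamma_0(n^*)$ with coefficients in $\Bbbk'$.

Up to a constant unit, $\nu=\eta(n\tau)^{24/h}\Delta^{-n/h}$. So $\nu$ transforms by a faithful character of the cyclic group $\Gamma_1(n)/(\Gamma_1(n)\cap\Gamma_0(n^*))$, which has order $h$. Decomposition into eigenspaces and the $q$-expansion principle give $R'=\Bbbk'R$.

On $R$, the Galois automorphism and the diamond operator indexed by $d$ both act by $a\mapsto da$. Galois descent now gives $R'=\Bbbk'\otimes R$ and

$$R^\Gamma=\mathcal O_\Bbbk(n^*),\qquad\Gamma=(\mathbb Z/n)^\times/\{\pm1\}.$$

Thus $Y=\operatorname{Spec}R$ and $Y/\Gamma$ are forms of coarse modular curves of invertible level. Both are smooth over $\Bbbk$ [KM].

*Step 3: taking norms.* The map $Y\to Y/\Gamma$ is finite flat of degree $N=|\Gamma|$. Its fibres define a finite monomorphism

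$$Y/\Gamma\to\operatorname{Hilb}^NY=\operatorname{Sym}^NY,$$

which is therefore a closed immersion. So $R^\Gamma$ is spanned by the coefficients of the polynomials $\prod_{\gamma\in\Gamma}\sum_it_i\,\gamma(r_i)$, with $r_i\in R$.

Clear denominators and realize each $r_i$ by a manifold $X_i$ from Step 1. By (1), each coefficient is the value of an invariant union of components of the norm of $\bigsqcup X_i$. ∎

## 5. Elements of order divisible by $p$

Put $w_r=\Delta(p^r\tau)/\Delta(\tau)$ and $w=w_1$. Modulo $p$, the series $w^{-1}\equiv\Delta^{1-p}$ is a polynomial in $j$ whose roots are exactly the supersingular values.

**Lemma 5.1.** *Let $p\nmid M$ and $r,l\ge1$.*

*(a) $\mathcal O(Mp^r)$ is a finite $\mathbb Z_{(p)}[j,w_r]$-module.*

*(b) $\mathcal O(Mp^r)=\mathcal O(M)[w^{24}]+p^l\mathcal O(Mp^r)$.*

*Proof.* Let $\mathcal N$ be the normalization of $\mathbb Z_{(p)}[j]$ in level $\Gamma_0(Mp^r)$. Consider the component of its special fibre through $\infty$. It is reduced, and its ordinary locus maps isomorphically to that of $Y_0(M)_{\mathbb F_p}$ [KM, Ch. 13]. The ring $\mathcal O(Mp^r)$ consists of the elements of $\mathcal N[1/p]$ with no pole along this component.

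The expansions of $w_r^{-1}$ at the cusps are $d^{12}\Delta(\tau)/\Delta((d'\tau+b)/d)$ with $dd'=p^r$. So $w_r^{-1}$ lies in $\mathcal N$ and vanishes on all the other components. On the component through $\infty$ it is a power of $w^{-1}$.

Hence $\mathcal O(Mp^r)=\mathcal N[w_r]$, and its special fibre is the ordinary locus of $Y_0(M)_{\mathbb F_p}$. Both claims follow. ∎

**Lemma 5.2.** *Let $\langle c\rangle$ be a cyclic $p$-group, and let $V$ be a spin representation with free action on its sphere. Let $X$ be a good spin manifold that bounds nonequivariantly. For $N\ge\dim V$ there is a good manifold with*

$$W_c=W_c(X)^N/W_c(\mathrm{pt},V).$$

*If $c$ has order 2 and $\dim X=\dim V=8$, then $N=4$ suffices.*

*Proof.* The bundle with fibre $X$ over $S(V)/\langle c\rangle$ defines a class $x$ in reduced spin cobordism. So $x^N=0$ for $N\ge\dim V$. By Poincaré duality, $X^N\times S(V)$ then bounds a free spin manifold. Glue it to the product of $X^N$ with the unit disc of $V$.

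For the last claim we use the groups $\pi_iMSpin$ [ABP]. For $i=1,\dots,7$ they are $\mathbb Z/2,\mathbb Z/2,0,\mathbb Z,0,0,0$. For $i=10,\dots,15$ they are $(\mathbb Z/2)^3,0,\mathbb Z^3,0,0,0$. Multiplication by the Hopf map sends $\pi_8$ onto $\pi_9$.

The class $\kappa=2-[C_2]$ on $\mathbb{RP}^7$ therefore satisfies $8\kappa=0$, as well as $\kappa^2=2\kappa$. It restricts to the Hopf map on $\mathbb{RP}^1$.

So $x=\kappa x_0+x_1$, with $x_0\in\pi_8$ and $x_1$ of skeletal filtration at least 2. Then $4x_1=0$ and $x_1^4=0$. The binomial theorem gives $x^4=0$. ∎

Let $\mathcal G_*$ be the graded $\mathbb Z_{(p)}[\Delta^{\pm24}]$-algebra of values $W_c$ of good $C_p$-pairs. The weight is half the dimension. By Corollary 3.3(a),

$$\phi\,(p-\mathrm{reg})\in A_p(C_p)\quad\text{for every }\phi\in\mathcal G_0\cap\mathbb Q((q)).\tag{4}$$

**Proposition 5.3.** *We have $w^{24}\in\mathcal G_0$. For $p=2,3$, a positive power of $w_2$ also lies in $\mathcal G_0$.*

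*Proof.* The eta identities below are the classical ones of Jacobi and of J. and P. Borwein.

*Case $p=2$.* Put $\theta=\eta(\tau)^2/\eta(2\tau)$, $F=\theta^8$ and $y=(\eta(4\tau)/\eta(\tau))^8$. Then

$$\sigma(a)^{-2}=-\theta^4/4,\qquad\wp(a)=-\theta^4(1+32y)/6,\qquad\Delta/F^3=w=y+16y^2.$$

An isolated fixed point in dimension 8 contributes $F/16$. The group $\Omega_7^{Spin}(BC_2)\cong\mathbb Z/16$ is generated by $\mathbb{RP}^7$, so $F\in\mathcal G_*$.

Next take $\mathbb{CP}^2$ as a fixed component, with a rank 4 normal bundle stably inverse to its tangent bundle. By (3), it contributes $-(1+32y)F/16$. Adding isolated points gives the fixed data of a good closed manifold. Integrality of the index forces the signed number of points to be $1$ modulo 16, so we may use one point. After reversing orientation, the value is $f=2yF$.

The nonequivariant Witten genus is congruent to $f$ modulo 2, so it is even. Its first two coefficients identify $\Omega_8^{Spin}$ with $\mathbb Z^2$. Subtracting a free manifold therefore makes our manifold bound nonequivariantly. Lemma 5.2 gives $y^4F^5\in\mathcal G_*$. Now

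$$(\Delta-4f^2F)^4=(y^4F^5)F^7.$$

So $F$ is a unit in the integral extension $\mathcal G_*[\Delta]$, and hence in $\mathcal G_*$. Thus $w^{24}$ and $y^4$ lie in $\mathcal G_0$. Finally, $y^3=w_2$.

*Odd $p$.* Spin and oriented bordism agree away from 2. So we may use linear actions on $\mathbb{CP}^{p-1}$ and $\mathbb{CP}^2$ with isolated fixed points as good manifolds. The first gives

$$F=\eta(\tau)^{2p}/\eta(p\tau)^2=\pm p/\mathsf e\in\mathcal G_*.$$

We also have $\sigma(ka),\sigma'(a)\in\mathcal G_*$. Since $F^{12}=\Delta^{p-1}/w$, we must show that $F$ is a unit.

*Case $p=3$.* Put $y=(\eta(9\tau)/\eta(\tau))^3$. Then

$$\sigma(a)^{-4}=F^2/9,\qquad2\sigma'(a)=1+9y,\qquad\Delta=F^6(y+9y^2+27y^3).$$

Let $c$ act on $\mathbb{HP}^2$ by $\operatorname{diag}(1,e^a,e^a)$. The fixed set is a point and a 2-sphere, so the action is good. The point contributes $\pm F^2/9$, and the sphere contributes a constant multiple of $(1+9y)F^2$.

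The constant term of the sum vanishes, because $\mathbb{HP}^2$ has no harmonic spinors. So $f=yF^2\in\mathcal G_*$. Now $\Delta=F^4f+9F^2f^2+27f^3$, and $F$ divides 3. Hence $F$ is a unit and $y\in\mathcal G_0$. Finally, $y^8=w_2$.

*Case $p\ge5$.* Suppose $F$ is not a unit. Choose a valuation $v$ on an algebraic closure of $\mathbb C((q))$ that is nonnegative on $\mathcal G_0$ and positive on $w^{-24}$. Measure an element of weight $k$ after dividing it by $\eta^{2k}$. Then $v\ge0$ on $\mathcal G_*$ and $v(F)>0$. So $v(p)>0$, and the Tate curve has good reduction at $v$.

Suppose first that $v(\mathsf e)>0$. All Pontryagin numbers of $L_{p\pm1}$ are divisible by $p$. Hence these manifolds lie in the ideal $(p,\mathbb{CP}^{p-1})$ of $p$-local oriented bordism [CF].

Give them the trivial action. Subtract a multiple of $\mathbb{CP}^{p-1}$ or $\mathbb{CP}^{p-1}\times\mathbb{CP}^2$, and a free manifold, so that they bound nonequivariantly. By Lemma 5.2, the resulting values have positive valuation. Thus $v(E_{p-1})>0$ and $v(E_{p+1})>0$, which is impossible.

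Suppose instead that $v(\mathsf e)=0$. Then every $\sigma(ka)$ is a unit, so $\zeta(a)$ and $\wp'(a)$ are integral. The point $a$ therefore reduces to a point $\bar a\ne0$. The elliptic function $g(z)=\sigma(z-a)^p/\sigma(z)^p$ satisfies

$$\frac{g'}g=p\Big(\frac12\,\frac{\wp'(z)+\wp'(a)}{\wp(z)-\wp(a)}-\zeta(a)\Big).$$

A constant multiple of $g$ reduces to a function with divisor $p(\bar a)-p(0)$ and zero differential. That function is a $p$th power. So $(\bar a)-(0)$ is principal, which is impossible. ∎

Let $\mathcal V_n$ be the ring of values of $A_p(C_n)$ at $c$.

**Proposition 5.4.** *For every $n$ there is $k$ with $p^k\mathcal O(n^*)\subset\mathcal V_n$.*

*Proof.* By Proposition 4.1, $\mathcal O(n^*)\subset\mathcal V_n[1/p]$, and we may assume $p\mid n$.

Call $f$ *$n$-bounded* if one power of $p$ multiplies all powers of $f$ into $\mathcal V_n$. These functions form a ring that is integrally closed in $\mathcal V_n[1/p]$. If $f$ is $n'$-bounded and $dn'\mid n$, then $f(d\tau)$ is $n$-bounded, by (1) and pullback.

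By Lemma 5.1(a), it suffices to show that $w_r$ is $n$-bounded, where $p^r$ exactly divides $n^*$. Proposition 5.3 and (4) show that $w$ is $p$-bounded, and that $w_2$ is $p$-bounded for $p=2,3$. Also

$$w_{r+r'}(\tau)=w_r(\tau)\,w_{r'}(p^r\tau).$$

So it remains only to show that, for $p=2$, the function $w_4$ is 4-bounded.

Keep $\theta,F,y$ from the case $p=2$ above. Put $u=\eta(2\tau)\eta(16\tau)^2/\eta(\tau)^2\eta(8\tau)\in\mathcal O(16)$. Then

$$\sigma(\pi i/2)^{-2}=-\tfrac12\theta^4(1+4u),\qquad(1+4u)^4=1+16y,\qquad w_4^2=u^{24}w_2(2\tau).$$

Let $c\in C_4$ act on $X_0=\mathbb{HP}^2$ by $\operatorname{diag}(1,i,-1)$. One fixed point contributes $\pm(1+4u)^2F/4$, and the other two contribute $\pm(1+4u)F/8$ each. The constant term vanishes, so $W_c(X_0)=\pm u(1+4u)F$.

The manifold $2X_0\sqcup-(C_4\times_{C_2}X_0)$ bounds nonequivariantly. Its singular set consists of points and four 4-spheres, and the values of $\lambda$ on the spheres sum to zero. Join these spheres by equivariant connected sums along orbits $C_4/C_2$. The result is good.

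Lemma 5.2, with $\dim V=N=4$, now gives a good 36-manifold with

$$W_c=\pm8u^4(1+4u)^5\theta^{36}.$$

By Corollary 3.3(a), $(8u^4(1+4u)^5)^{16}w^{-24}$ is 4-bounded.

Let $v$ be any valuation that is nonnegative on the 4-bounded functions. These include $y$ and $w^{\pm1}$, and $w=y(1+4u)^4$. So $v(y)=v(1+4u)=0$, and $v(8u^4)\ge0$.

If $v(u)<0$, then $v(2u)>0$. The identity $y=u(1+2u)(1+4u+8u^2)$ would then give $v(y)<0$. Thus $u$ is integral over the 4-bounded functions. Hence $u$ and $w_4$ are 4-bounded. ∎

## 6. A dihedral construction at the prime 2

Let $p=2$, let $m\ge3$ be odd, and fix $r,l\ge1$. Put $J=(C_m\times\mu_{2^r})\rtimes\{\pm1\}$, with $-1$ acting by inversion.

Let $S$ be the affine scheme over $\mathbb Z/2^l$ classifying ordinary elliptic curves with a point of order $m$. Its ring of functions is $\mathcal M_*(m)[a_1^{-1}]_0/2^l$.

With $a=2\pi i/m$, define

$$t(z)=\frac{\sigma(z)\sigma(z+a)\sigma(2a)}{\sigma(a-z)\sigma(z+2a)},\qquad\psi(z)=\frac{\zeta(z+a)-\zeta(a)}{t(z)}.$$

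These have weights $-1$ and 2. The function $t$ is the standard parameter at the origin for the normal form of §4.

**Lemma 6.1.** *There are integral $q$-series $\alpha_\gamma$, indexed by $\gamma\in(\mathbb Z/2^r)^\times$ and with sum 1, with the following property. For every function $\phi$ on $S$ there is $f\in A_2(J)$ such that $f(c,e^z)$ is a weight zero element of $t\,\mathcal M_*(m)[t,\psi]$ and*

$$f(c,x)\equiv\phi\sum_\gamma\alpha_\gamma(x^\gamma-1)\pmod{2^l}\qquad(x\in\mu_{2^r}).$$

*Proof.* *Step 1: every such weight zero element is realized.* Let $\chi$ be the standard character of $\mu_{2^r}$, and put $X=\mathbb P(1\oplus\chi)\times\mathbb{CP}^1$. On the first factor, let $\mathcal H$ be the line bundle of the pole with tangent character $\chi$. On the second factor, let $\mathcal L=\mathcal O(1)$. Put

$$E=\mathcal H\mathcal L\omega\oplus\mathcal L^{-1}\omega\oplus\mathcal H^{-1}\omega\oplus\chi\omega .$$

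Then $\det(TX-E)=(\mathcal H\mathcal L\chi^{-1}\omega^{-2})^2$, so $(X,E)$ is a Real pair. Its singular set for $\mu_{2^r}\rtimes\{\pm1\}$ is 2-dimensional, so $\lambda$ vanishes there. By (2), its value is

$$\sigma(z+a)^2\sigma(a)\sigma(a-z)\,\frac{\zeta(z+a)-\zeta(a)}{\sigma(z)} .$$

Put $\Pi=\prod_{k=1}^{m-1}\sigma(ka)^2\sigma(z+ka)^2$. After multiplication by a power of $\Pi$, each of $a_1,a_2,a_3,t,\psi$ is a combination of values of good Real pairs. The bundle for $t$ contains the summand $\chi$. So Corollary 3.3(b) applies to every monomial divisible by $t$.

The normalized values of $\Pi^{72}$ are products of Siegel functions at points whose order is not a power of 2. They are units in the integral closure of $\mathbb Z_{(2)}[j]$ [KL, Ch. 2]. So we may cancel $\Pi$ as in §4.

*Step 2: inverting $a_1$.* Put $x=e^z$. The $q$-coefficients of $t$ and $\psi$ define elements of $\mathbb Z_{(2)}[e^a][x]/(x^{2^r}-1)$. Modulo $(2,x-1)$, the $q$-expansions give

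$$a_1\equiv1,\qquad\psi\equiv\zeta'(a)\equiv\zeta''(a)\equiv a_3.$$

So $1-a_1\psi/a_3$ is nilpotent modulo $2^l$. Since $a_3$ is a unit, $a_1^{-1}$ is congruent modulo $2^l$ to an element of $\mathcal M_*(m)[\psi]$.

Let $\widehat E$ be the formal group of the universal curve over $S$. It has coordinate $a_1t$. Thus Step 1 realizes, modulo $2^l$, every function on $\widehat E[2^r]$ that vanishes at the origin.

*Step 3.* The scheme $\operatorname{Isom}(\widehat E[2^r],\mu_{2^r})$ is an étale $(\mathbb Z/2^r)^\times$-torsor over $S$. Choose a function $\alpha$ of trace 1 on it. Then $\phi\sum_\gamma\gamma(\alpha)(x^\gamma-1)$ descends to a function on $\widehat E[2^r]$ vanishing at the origin. Evaluate it on the Tate curve. ∎

## 7. Proof of Theorem B

We show $V\in A_p(G)$ by induction on $|G|$.

**Reductions.** By Solomon's induction theorem, the trivial character is a $\mathbb Z_{(p)}$-combination of permutation characters induced from $p$-hyperelementary subgroups. So we may assume $G=C\rtimes P$, where $C=\langle c\rangle$ has order $m$ prime to $p$ and $P$ is a $p$-group. Put $K=C_P(c)$.

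Let $\epsilon$ be the indicator function of the elements whose $p'$-part generates $C$. By Dress's description of the idempotents of the $p$-local Burnside ring, $1-\epsilon$ is a $\mathbb Z_{(p)}$-combination of permutation characters induced from proper subgroups. It therefore suffices to realize $\epsilon V$.

Let $\mathcal F$ be the ring of class functions $f$ such that $f(g)\in\mathcal O(|g|^*)$ and $f(g)$ depends only on $\langle g\rangle$. Proposition 5.4 and Artin induction give an $l$ with

$$p^l\mathcal F\subset A_p(G).$$

Put $A'=\epsilon\,(A_p(G)\cap\mathcal F)$, and regard its elements as functions $k\mapsto f(ck)$ on $K$. We need only find an element of $A'$ congruent to $k\mapsto T_{ck}$ modulo $p^l$.

Pull back Proposition 4.1 along $G\to C\rtimes\operatorname{Aut}C$. This shows that $A'$ contains every constant function with value in $\mathcal O(m^*)$. In particular it contains $T_c$.

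Let $\rho$ be an eigenspace of $c$ in the complexification of a rational representation of $G$. Its $K$-character takes values in $\mathbb Q(\mu_m)\cap\mathbb Q(\mu_{p^\infty})=\mathbb Q$. So this character depends only on the order of the eigenvalue, and it is $P$-invariant.

Consequently, the functions $k\mapsto\operatorname{tr}(ck|V_i)-\operatorname{tr}(c|V_i)$ are integer combinations of functions $\rho-\rho(1)$. Expanding them in a basis of the lattice they span gives a finite sum

$$T_{ck}-T_c=\sum_\rho\phi_\rho\,(\rho(k)-\rho(1)).$$

Each $\phi_\rho$ has integer coefficients and is a rational combination of the series $T_{ck}$. So $\phi_\rho\in\mathcal O(m^*p^r)$ for large $r$. By Lemma 5.1(b), it remains to prove the following.

**Claim.** *For every $i\ge0$, the function $w^{24i}(\rho-\rho(1))$ is congruent modulo $p^l$ to an element of $A'$.*

**Case 1: $p$ is odd, or $m=1$.** Here $\rho$ is the character of a rational representation of $K$. For odd $p$ this is Roquette's theorem that odd $p$-groups have trivial Schur indices. By the Ritter–Segal theorem, a rational representation of a $p$-group is a virtual permutation representation.

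So $\rho-\rho(1)$ is an integer combination of characters $\operatorname{Ind}_{K_1}^K(p-[K_1/K_2])$ with $[K_1:K_2]=p$. By (4) and Proposition 5.3,

$$w^{24i}(\rho-\rho(1))\in A_p(K)\quad\text{for all }i\ge0.$$

If $P=K$, we are done. Otherwise $p$ is odd and $m\ge3$. Multiply by an element of $A_p(C)$ with value $\vartheta\in\mathcal M_0(m)$, and induce from $C\times K$. The value at $ck$ becomes

$$\operatorname{Tr}_{P/K}(\vartheta)\,w^{24i}(\rho(k)-\rho(1)).$$

An ordinary elliptic curve in odd characteristic $p$ has no automorphism of order $p$. So the trace ideal of $P/K$ acting on $\mathcal M_0(m)$ vanishes only at supersingular points in characteristic $p$.

Choose $h\in\mathbb Z[j]$ with $h\equiv w^{-24}\pmod p$. For large $N$, the trace ideal contains $h^{p^N}$, and $h^{p^N}\equiv w^{-24p^N}\pmod{p^l}$. Replacing $i$ by $i+p^N$ proves the Claim.

**Case 2: $p=2$ and $m\ge3$.** We adapt Symonds's form of Brauer induction [S].

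Ordinary curves in characteristic 2 have only the automorphisms $\pm1$. So $\Gamma=(\mathbb Z/m)^\times/\{\pm1\}$ acts freely on the scheme $S$ of §6. Choose a function $\vartheta$ on $S$ with $\Gamma$-trace 1. Modulo $2^l$, the series $w$ is a Laurent polynomial in $j$, by Lemma 5.1(b). Take $f$ from Lemma 6.1, with $\phi=\vartheta w^{24i}$ and $2^r\ge|P|$.

Let $P'\le P$ consist of the elements sending $c$ to $c^{\pm1}$. It acts on the eigenspace $\rho$, if we compose the elements that invert $c$ with complex conjugation.

Triangulate $\mathbb P(\rho)$ equivariantly. The stabilizer $P'_\delta$ of a simplex $\delta$ acts on the line over its barycentre. This defines a homomorphism $C\rtimes P'_\delta\to J$. Let $f_\delta$ be the pullback of $f$, and sum over orbits of simplices:

$$f'=\sum_\delta(-1)^{\dim\delta}\operatorname{Ind}f_\delta\in A_2(C\rtimes P').$$

The fixed set of $k\in K$ is the union of the projectivized eigenspaces of $k$. Each has Euler characteristic equal to the multiplicity of its eigenvalue. Summing over the eigenvalues $x$ of $k$, with multiplicity, we get

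$$f'(ck)=\sum_xf(c,x)\equiv\phi\sum_\gamma\alpha_\gamma\big(\rho(k^\gamma)-\rho(1)\big)=\vartheta w^{24i}\big(\rho(k)-\rho(1)\big).$$

The last equality holds because $\rho$ is rational-valued.

Induce $f'$ to $G$. Then sum its pullbacks under the automorphisms that fix $P$ and send $c$ to $c^d$, where $d$ runs over representatives of $\Gamma$ modulo the image of $P$. The result has value

$$\sum_{d\in\Gamma}\sum_xf(c^d,x)$$

at $ck$. Each summand is a modular function for $\Gamma_1(m|k|)$. The sum is invariant under all diamond operators and Galois automorphisms, so it lies in $\mathcal O(m|k|)$. Since $\vartheta$ has trace 1, the sum is congruent to $w^{24i}(\rho(k)-\rho(1))$. This proves the Claim.

Thus $V\in A_p(G)$ for every $p$, and so $V\in A(G)$. Lemma 2.2 completes the proof of Theorems B and A. ∎
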